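\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem*{defnn}{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The mass-critical NLS on nontrapping perturbations of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large data global wellposedness in $L^2$ for the mass-critical nonlinear Schr\"odinger equation on $\R^d$, $d\ge2$, for every smooth nontrapping metric that is Euclidean outside a compact set. The metric need not be close to flat and may have conjugate points. In the defocusing case the data are arbitrary. In the focusing case the mass must lie below that of the Euclidean ground state, which is the sharp threshold for uniform spacetime bounds. The proof is an induction on mass that reduces the problem to Dodson's theorem. Its main ingredients are an inverse Strichartz theorem for the curved propagator, derived from $\ell^2$ decoupling, and an extinction lemma for fast moving wave packets.
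\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a smooth Riemannian metric on $\R^d$, $d\ge2$. We assume throughout that $g$ is Euclidean on $\{|x|\ge R\}$ for some $R$, and that it is \emph{nontrapping}: every nonconstant geodesic leaves every compact set. Our subject is the Cauchy problem
\begin{equation}\label{nls}
i\partial_tu=-\Delta_gu+\mu|u|^{\frac4d}u,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
The sign $\mu=1$ is called defocusing and $\mu=-1$ focusing. The flow conserves the mass $M(u)=\int|u|^2\,dg$. When $g$ is flat, the rescaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ maps solutions to solutions of the same mass, whence the name \emph{mass-critical}. It also respects the quantity
\[
S_I(u)=\int_I\int_{\R^d}|u|^q\,dx\,dt,\qquad q=\tfrac{2(d+2)}d .
\]

\begin{defnn}
A \emph{solution} on an interval $I$ is a function which belongs to $C_tL^2_x\cap L^q_{t,x}$ on compact subintervals of $I$ and obeys the Duhamel formula for \eqref{nls}.
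\end{defnn}

The Strichartz estimates of Staffilani and Tataru \cite{ST} yield local solutions for all $L^2$ data and global solutions for small data. For large data the local lifespan depends on the shape of $u_0$, so conservation of mass does not imply global existence. This was a long-standing problem even for the flat metric. It was solved for radial data in \cite{TVZ,KTV,KVZ}, and in general by Dodson. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^{1+4/d}=Q$, and put
\[
M_*=\infty\ \text{ if }\mu=1,\qquad M_*=\|Q\|_{L^2}^2\ \text{ if }\mu=-1.
\]

\begin{thm}[Dodson \cite{D1,D2,D3}]\label{dodson}
If $g$ is the Euclidean metric and $M(u_0)<M_*$, then \eqref{nls} has a unique global solution, and $S_\R(u)<\infty$.
\end{thm}

For energy-critical equations, the Euclidean theorem has been carried over to many settings without symmetries. Examples include the torus \cite{IP}, the exterior of a convex obstacle \cite{KVZ2} and the harmonic oscillator \cite{J1}. Closest to the present paper, Jao \cite{J2} proved global wellposedness for the quintic equation on $\R^3$ with exactly the metrics considered here.

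The mass-critical theory is less developed, because an $L^2$ function can concentrate around any momentum. With the large data problem in view, Jao, Killip and Visan \cite{JKV} and Jao \cite{J3} proved inverse Strichartz theorems for certain potentials of quadratic growth. Liu \cite{Liu} has recently extended Theorem~\ref{dodson} to inverse-square potentials. In these works the principal part of the operator is flat. To our knowledge, large data global wellposedness in $L^2$ has not been established for any nonflat metric in our class, however small its curvature. We prove it for all of them.

\begin{thm}\label{main}
Let $d\ge2$, and let $g$ be smooth, nontrapping and Euclidean outside a compact set. If $M(u_0)\le M<M_*$, then \eqref{nls} has a unique global solution, and for every compact interval $I$,
\begin{equation}\label{bound}
S_I(u)\le C(M,g)\,(1+|I|).
\end{equation}
\end{thm}

In the focusing case \eqref{bound} fails at $M=M_*$; see the remark at the end of Section~\ref{s:conc}. We do not prove scattering, and the argument gives no explicit value for $C(M,g)$.

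\textbf{Proof outline}. The strategy comes from \cite{J1}. Since \eqref{bound} is local in time, counterexamples of nearly minimal mass can be placed on time intervals whose lengths tend to zero. They can then concentrate only at vanishing length scales. A concentrated bubble is compared first with a solution of the flat equation, which Theorem~\ref{dodson} controls, and later with a linear solution. No monotonicity formula for $g$ is required. In place of a full profile decomposition we remove a single bubble, as in \cite{Bo}. Three problems arise at the level of $L^2$.

The first is to find a bubble, although the usual dispersive estimate fails in the presence of conjugate points. In Section~\ref{s:cc} we use local smoothing, in the manner of \cite{ST}, to pass to times that are too short for refocusing. We then select a time scale by a refined fractional integration inequality, an idea taken from \cite{JKV}. At that scale we use the decoupling theorem of Bourgain and Demeter \cite{BD}, which we transfer to variable coefficients by approximation on small boxes, following Beltran, Hickman and Sogge \cite{BHS}. This takes the place of the bilinear restriction estimates used in the flat theory; for variable coefficient versions of those, see \cite{Lee,ScT}.

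The second problem is to show that a bubble, once dispersed, does not form again. Statements of this kind are called extinction lemmas after \cite{IP}. Curvature can undo spreading in the directions transverse to the motion, but it cannot reunite components that travel along one geodesic at different speeds. This mechanism appears in \cite{J2}, where it is attributed to Tataru, for bubbles with no momentum. In Section~\ref{s:conc} we extend it to fast bubbles.

The third problem has no energy-critical counterpart. A bubble of width $r$ and momentum $\xi$ lives for a time $r^2$, and so travels a distance of order $r^2|\xi|$. If $r^2|\xi|\sim1$, the curvature survives in the limit equation. If $r^2|\xi|\to\infty$, the bubble may cross the curved region in a negligible fraction of its life and be torn apart there. In Section~\ref{s:proof} we avoid both regimes by choosing when to look. In the first we follow the bubble until it has left the curved region. In the second we catch it far away, and run time in the direction in which it recedes.

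\section{Preliminaries}

\subsection{Notation and basic estimates}
Implicit constants may depend on $d$ and $g$, and we pass to subsequences without relabelling. We write $L^p(I)$ for $L^p(I\times\R^d)$, $B_\rho$ for the ball of radius $\rho$ about the origin, and $D=-i\nabla$. Set
\[
\beta=\tfrac1{d+2},\qquad\text{so that}\qquad \tfrac1{q'}-\tfrac12=\beta,\quad 1-\tfrac2q=2\beta .
\]
Multiplication by $(\det g)^{1/4}$ is unitary from $L^2(dg)$ to $L^2(dx)$, and it turns \eqref{nls} into
\begin{equation}\label{eq}
i\partial_tu=Hu+\kappa(x)F(u),\qquad H=D_ig^{ij}D_j+W,\qquad F(u)=|u|^{\frac4d}u.
\end{equation}
Here $\kappa=\mu(\det g)^{-1/d}$, $W$ is smooth, real and supported in $\overline{B_R}$, and $H\ge0$. We work with \eqref{eq} from now on, and write $U(t)=e^{-itH}$ and $U_0(t)=e^{it\Delta}$.

A \emph{trajectory} is an integral curve of the Hamilton field of $p(x,\xi)=g^{ij}(x)\xi_i\xi_j$. It projects to a geodesic of speed $2\sqrt p$. By nontrapping and compactness, a geodesic meets $B_{R+3}$ in at most one segment, of bounded length, and it is straight elsewhere. Consequently,
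\begin{equation}\label{length}
\text{a geodesic has length }O(\rho)\text{ inside any ball of radius }\rho.
\end{equation}

\begin{lma}[Strichartz and local smoothing \cite{Doi,ST}]\label{str}
If $t_0\in I$ and $|I|\le2$, then
\[
\|u\|_{L^\infty_tL^2_x\cap L^q(I)}\lesssim\|u(t_0)\|_2+\|(i\partial_t-H)u\|_{L^1_tL^2_x+L^{q'}(I)} .
\]
Moreover $\|\chi U(t)f\|_{L^2_t(I;H^{1/2})}\lesssim_\chi\|f\|_2$ for each $\chi\in C_c^\infty(\R^d)$.
\end{lma}

\subsection{Littlewood--Paley theory and short times}
Fix a smooth even function $m$, equal to $1$ on $[-1,1]$, supported in $[-2,2]$, and such that $\sqrt m$ and $\sqrt{1-m}$ are smooth. For $\lambda\ge1$ let
\[
m_\lambda=m(\sqrt H/\lambda),\qquad P_\lambda=(m_\lambda-m_{\lambda/2})^{1/2}.
\]
These are semiclassical pseudodifferential operators. The kernel of $m_\lambda$ is bounded by $k_\lambda(x-y)$, where $k_\lambda(x)=C\lambda^d\langle\lambda x\rangle^{-d-1}$. Local smoothing gives
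\begin{equation}\label{ls}
\|\chi P_\lambda U(t)f\|_{L^2([0,1])}\lesssim_\chi\lambda^{-1/2}\|P_\lambda f\|_2 .
\end{equation}
If $\delta>0$ is small enough, then for $0<|t|\le\delta/\lambda$,
\begin{gather}
\|m_\lambda U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-d/2},\label{disp}\\
\|\chi P_\lambda U(t)(1-\tilde\chi)\|_{L^2\to L^q}\lesssim\lambda^{-1},\label{speed}
\end{gather}
whenever $\tilde\chi=1$ on the unit neighborhood of $\supp\chi$. The first bound is the dispersive estimate of Burq, G\'erard and Tzvetkov \cite[Section 2 and Appendix]{BGT}. The second follows from finite speed of propagation for $\cos(s\sqrt H)$.

Let $d_g$ be the Riemannian distance. Choose $\iota>0$ so small that on $\{|x-y|<\iota\}$ the function $d_g^2$ is smooth, with bounded derivatives, and $-\frac12\partial_x\partial_yd_g^2$ is close to $g(x)$. Fix $\iota_0\ll\iota$. The leading term of the Hadamard parametrix is
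\[
K(t)f(x)=(4\pi it)^{-d/2}\int e^{id_g(x,y)^2/4t}a(x,y)f(y)\,dy .
\]
Here $a$ is the solution of the first transport equation with $a(x,x)=\sqrt{\det g(x)}$, multiplied by a cutoff that equals $1$ for $|x-y|\le\iota_0/2$ and vanishes for $|x-y|\ge\iota_0$.

\begin{lma}\label{had}
The operators $K(t)$, $0<|t|\le1$, are uniformly bounded on $L^2$. If $\delta\ll\iota_0$ and $|t|\le\delta/\lambda$, then $\|m_\lambda(U(t)-K(t))\|_{L^2\to L^2}\lesssim|t|$.
\end{lma}

\begin{proof}
By the eikonal and transport equations, $(i\partial_t-H)K(t)$ has the same form as $K(t)$, with an amplitude $a_0+t^{-1}a_1$ in which $a_1$ is supported where $|x-y|\sim\iota_0$. H\"ormander's $L^2$ theorem \cite{Ho} bounds $K(t)$ and the operator with amplitude $a_0$. On the support of $a_1$ the $x$-gradient of the phase is $\gtrsim\iota_0/|t|$, whereas $m_\lambda$ localizes to frequencies $\lesssim\delta/|t|$. That term therefore contributes $O(|t|^\infty)$. Since $K(t)\to1$ strongly as $t\to0$, the Duhamel formula concludes the proof.
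\end{proof}

We fix such a $\delta$ for the rest of the paper.

\subsection{Frames}
Given $t_0$, $z=(x_0,\xi_0)$ and $0<r\le1$, let $(x(t),\xi(t))$ be the trajectory through $z$ at time $t_0$. Writing $t=t_0+r^2s$, define
\[
G(s)\psi(x)=r^{-\frac d2}e^{i(t-t_0)p(z)+i\xi(t)\cdot(x-x(t))}\,\psi\Bigl(\frac{x-x(t)}r\Bigr),\qquad(\tilde Gv)(t)=G(s)v(s).
\]
Then $G(s)$ is unitary on $L^2$, while $\tilde G$ and $r^{-2}\tilde G$ are isometries of $L^q_{t,x}$ and $L^{q'}_{t,x}$ respectively. We call $(s,y)$, where $y=(x-x(t))/r$, the \emph{frame variables}. A computation gives
\begin{equation}\label{conj}
\begin{gathered}
(i\partial_t-H)\tilde Gv=r^{-2}\tilde G(i\partial_s-\cH(s))v,\\
\cH(s)=D_ig^{ij}(x+ry)D_j+\zeta_i(b_1^{ij}D_j+D_jb_1^{ij})+\zeta_i\zeta_jb_2^{ij}+r^2W(x+ry),
\end{gathered}
\end{equation}
where $x=x(t)$, $\zeta=r^2\xi(t)$, and
\[
b_1^{ij}=\frac{g^{ij}(x+ry)-g^{ij}(x)}r,\qquad b_2^{ij}=\frac{g^{ij}(x+ry)-g^{ij}(x)-ry\cdot\nabla g^{ij}(x)}{r^2}.
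\]
As a function of $s$, the pair $(x,\zeta)$ is again a trajectory.

\begin{define}
A \emph{frame} is a sequence $(t_n,x_n,\xi_n,r_n)$ with $r_n\to0$. We denote the associated objects by $x_n(t)$, $G_n$, $\tilde G_n$ and $\cH_n$. A frame is
\begin{itemize}
\item \emph{near} if $x_n$ and $r_n^2\xi_n$ are bounded;
\item \emph{narrow} if it is near and $r_n^2\xi_n\to0$;
\item \emph{far} on an interval $\Sigma$ if $\inf_{s\in\Sigma}|x_n(t_n+r_n^2s)|\to\infty$;
\item \emph{outgoing} if $x_n\cdot\xi_n\ge0$ and either $|x_n|\to\infty$, or else the frame is near, $|x_n|\ge R+3$ and $r_n|\xi_n|\to\infty$.
\end{itemize}
\end{define}

For a near frame, \eqref{conj} shows that along a subsequence $\cH_n(s)\psi\to\cH_\infty(s)\psi$ in $L^2$. The convergence is uniform for bounded $s$ and for $\psi$ in bounded subsets of the Schwartz space, and $\cH_\infty(s)$ is the Weyl quantization of a real quadratic form. For a far frame, $\cH_n(s)$ eventually agrees with $\cH_\infty=-\Delta$ on each compact set. In both cases $\kappa(x_n(t)+r_ny)$ converges pointwise, and we obtain the \emph{limit equation}
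\begin{equation}\label{lim}
i\partial_sv=\cH_\infty(s)v+\kappa_\infty(s)F(v).
\end{equation}
The coefficient matrix of $D_iD_j$ in $\cH_\infty$ is positive definite. Its metaplectic propagator therefore obeys the dispersive estimate for short times. The resulting Strichartz estimates show that solutions of \eqref{lim} in $L^\infty_sL^2_y\cap L^q_{s,y}$ are determined by their value at any one time.

For an outgoing frame and $s\ge0$, \eqref{lim} is the Euclidean equation. For a narrow frame with $x_n\to x_\infty$ we have $\cH_\infty=g^{ij}(x_\infty)D_iD_j$ and $\kappa_\infty=\kappa(x_\infty)$, and a mass-preserving linear change of variables again makes \eqref{lim} Euclidean. In the narrow case, \eqref{conj} and Lemma~\ref{str} also give, for each Schwartz function $\psi$ and each $s_*<\infty$,
\begin{equation}\label{window}
U(r_n^2s)G_n(0)\psi-G_n(s)e^{-is\cH_\infty}\psi\to0\quad\text{in }L^\infty_tL^2_x\cap L^q_{t,x}\text{ on }|s|\le s_* .
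\end{equation}

Lastly we recall the propagation of coherent states. Let $G_z$ denote the operators above with $t_0=0$ and $r=\sigma$, and put $\gamma_z=G_z(0)[\pi^{-d/4}e^{-|y|^2/2}]$.

\begin{lma}[Combescure--Robert \cite{CR}]\label{coh}
Fix $A,C>0$. If $z=(x_0,\xi_0)$ and $|x_0|+\sigma^2|\xi_0|+|s|\le C$, then
\[
U(\sigma^2s)\gamma_z=G_z(s)\Psi_z+O_{L^2}(\sigma^A),
\]
where $\Psi_z$ is continuous in $z$ and lies in a bounded subset of the Schwartz space that depends only on $A$ and $C$.
\end{lma}

One obtains $\Psi_z$ by expanding \eqref{conj} in powers of $\sigma$ and solving order by order.

\section{Local theory}

We have $|F(u)-F(v)|\lesssim(|u|+|v|)^{4/d}|u-v|$. Together with Lemma~\ref{str}, this allows the Euclidean proofs of the next two results to be repeated; see \cite{KV}.

\begin{prop}[Local wellposedness]\label{lwp}
Each $u_0\in L^2$ has a unique maximal solution, and its mass is conserved. If the lifespan has a finite endpoint, then $S_I(u)=\infty$ on every one-sided neighborhood $I$ of that endpoint. If $M(u_0)$ is small, then $u$ is global and $S_I(u)\lesssim1$ whenever $|I|\le1$.
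\end{prop}

\begin{prop}[Stability]\label{stab}
Let $|I|\le1$, and let $\tilde u\in C_tL^2_x$ solve $(i\partial_t-H)\tilde u=\kappa F(\tilde u)+e$ on $I$ with $S_I(\tilde u)\le L$. If $\|e\|_{L^{q'}(I)}\le\eps_0(L)$, then the solution $u$ that agrees with $\tilde u$ at some $t_0\in I$ exists on $I$, and $\|u-\tilde u\|_{L^q(I)}\le C(L)\|e\|_{L^{q'}(I)}$.
\end{prop}

Let $\mathcal Z(M)$ be the supremum of $S_I(u)$ over all solutions of mass at most $M$ on compact intervals of length at most one. Define the \emph{critical mass}
\[
M_c=\sup\{M:\mathcal Z(M)<\infty\}>0.
\]
By Proposition~\ref{lwp}, Theorem~\ref{main} amounts to the inequality $M_c\ge M_*$.

\section{Concentration compactness}\label{s:cc}

\subsection{A refined estimate at a single scale}
For small $r$, the operator $K(r^2t)$ takes the following form in the coordinates $x/r$:
\begin{gather*}
Tf(t,x)=\int e^{i\Phi(t,x,y)}b(t,x,y)f(y)\,dy,\qquad\tfrac12\le t\le5,\\
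\Phi=\frac{d_g(rx,ry)^2}{4r^2t},\qquad b=(4\pi it)^{-d/2}a(rx,ry).
\end{gather*}
Everything in this subsection is uniform in $r$. It also applies to $T=U_0(t)$, with $g$ flat, $a=1$ and $\iota=\iota_0=\infty$. The amplitude is supported in $|x-y|\le\iota_0/r$, and on $|x-y|<\iota/r$ we have the following facts.
\begin{enumerate}
\item[(a)] The $(x,y)$-derivatives of $b$, and those of $\Phi$ of order at least two, are bounded. The maps $y\mapsto\nabla_x\Phi$ and $x\mapsto\nabla_y\Phi$ are bi-Lipschitz.
\item[(b)] With $p_r(x,\xi)=p(rx,\xi)$, we have $\partial_t\Phi+p_r(x,\nabla_x\Phi)=0$. The integral curves of $\partial_\xi p_r(x,\nabla_x\Phi)$ are the rescaled geodesics that leave $y$ at time zero; we call them \emph{rays} from $y$. The initial momentum of a ray is $-\nabla_y\Phi$. Along a ray, $\partial_x\partial_\xi p_r$ and the derivatives of $b$ and of the coefficients of $p_r$ are bounded.
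\end{enumerate}
Interpolating the $L^2\to L^2$ and $L^1\to L^\infty$ bounds gives
\begin{equation}\label{hy}
\|Tf\|_{L^q_{t,x}}\lesssim\|f\|_{q'}\le|\supp f|^\beta\|f\|_2 .
\end{equation}
Cubes are always dyadic, $\theta$ denotes a unit cube, and $f_\Gamma=1_\Gamma f$.

\begin{lma}[Tubes]\label{tubes}
Let $f$ be supported in a unit cube with center $y_0$. Then
\[
|Tf|\le\sum_{k\in\Z^d}c_k1_{\cT_k},\qquad\sum_kc_k^2\lesssim\|f\|_2^2,
\]
where the sets $\cT_k$ are disjoint and each stays within distance $O(1)$ of a ray from $y_0$. If $f'$ is supported in a unit cube at distance at least $\Lambda\ge1$ from the first, then
\begin{equation}\label{bil}
\|Tf\,Tf'\|_{L^{q/2}_{t,x}}\lesssim\Lambda^{-2\beta}\|f\|_2\|f'\|_2 .
\end{equation}
\end{lma}

\begin{proof}
Expand $\Phi$ to first order in $y$ about $y_0$. By (a) the remainder is uniformly smooth in $y$, so
\[
|Tf(t,x)|\lesssim\int|\hat f(\eta-\nabla_y\Phi(t,x,y_0))|\langle\eta\rangle^{-d-1}\,d\eta .
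\]
Let $\cT_k$ be the part of the support of $Tf$ where $-\nabla_y\Phi(t,x,y_0)\in k+[0,1)^d$, and let $c_k=C\int|\hat f(k+\eta)|\langle\eta\rangle^{-d-1}d\eta$. This proves the first claim.

Suppose that tubes $\cT_k$ and $\cT'_{k'}$, for $f$ and $f'$, meet at times $t_1<t_2$. The momentum of a short geodesic of duration $t_2-t_1$ is a Lipschitz function of its endpoints, with constant $O((t_2-t_1)^{-1})$. Hence the momenta of the two rays at time $t_1$ differ by $O((t_2-t_1)^{-1})$. By (a) they differ by at least $c\Lambda-C$. It follows that $|\cT_k\cap\cT'_{k'}|\lesssim\Lambda^{-1}$, and therefore
\[
\|Tf\,Tf'\|_{L^2_{t,x}}\lesssim\Lambda^{-1/2}\|f\|_2\|f'\|_2.
\]
Since $1<q/2\le2$, interpolation with the trivial $L^1$ bound gives \eqref{bil}.
\end{proof}

\begin{lma}[Sparse inputs]\label{sparse}
There is $c>0$ with the following property. Let $f$ be supported in a cube of side $1\le\Lambda\lesssim\iota_0/r$. If $|\supp f|\le1$ and $|\theta\cap\supp f|\le\Lambda^{-\beta}$ for all $\theta$, then
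\[
\|Tf\|_{L^q([1,4])}\lesssim\Lambda^{-c}\|f\|_2.
\]
\end{lma}

\begin{proof}
By \eqref{hy} we may take $\Lambda$ large. Let $N$ be the largest dyadic number not exceeding $\Lambda^{\beta/(100d)}$. Let $\Gamma$ be a subcube of side $\rho\ge N^{50}$, and divide it into cubes $\Gamma'$ of side $\rho/N$. Put $\tau=N^3\rho^{-2}$ and $\ell=N^3\rho^{-1}$. We claim that for every $\eps>0$,
\begin{equation}\label{step}
\|Tf_\Gamma\|_{L^q(J)}\lesssim_\eps N^\eps\Bigl(\sum_{\Gamma'}\|Tf_{\Gamma'}\|_{L^q(J^+)}^2\Bigr)^{1/2}+N^{-2\beta}\|f_\Gamma\|_2,
\end{equation}
where $J^+\subset[\frac12,5]$ is the $3\tau$-neighborhood of the interval $J$.

Let $y_0$ be the center of $\Gamma$. Cover the support of $Tf_\Gamma$ over $J$ by boxes
\[
\{|t-t_0|\le\tau,\ |x-x(t)|\le\ell\},
\]
where $x(t)$ is a ray from $y_0$. The velocity field of these rays is Lipschitz, so we can arrange that the doubled boxes have bounded overlap.

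Fix one box. For $y\in\Gamma$ let $\tilde\Phi=\Phi(\cdot,y)-\Phi(\cdot,y_0)$ and $k(t)=\nabla_x\tilde\Phi(t,x(t))$. By (a) and (b),
\[
|k|\lesssim\rho,\qquad|\dot k|\lesssim|k|,\qquad\tfrac d{dt}\tilde\Phi(t,x(t))=-p_r(x(t),k(t)).
\]
Write $k_y=k(t_0)$, $P=p_r(x(t_0),\cdot)$ and $w=x-x(t)$. On the doubled box, Taylor's theorem gives
\[
\tilde\Phi(t,x)=\tilde\Phi(t_0,x(t_0))+w\cdot k_y-(t-t_0)P(k_y)+O(\tau^2\rho^2+\ell\tau\rho+\ell^2).
\]
The error is $O(N^{-1})$, and so is the oscillation of $b(\cdot,y)$ on the doubled box. Let $\omega(t,w)$ be a bump function that equals $1$ on the box and is supported in its double. Then $v_{\Gamma'}=\omega e^{-i\Phi(\cdot,y_0)}Tf_{\Gamma'}$ satisfies
\[
v_{\Gamma'}=\omega\int e^{i(w\cdot k_y-(t-t_0)P(k_y))}c(y)f_{\Gamma'}(y)\,dy+O(N^{-1}\|f_{\Gamma'}\|_1)
\]
pointwise, with $c(y)$ bounded.

The frequencies $(-P(k_y),k_y)$, $y\in\Gamma'$, lie in a cap of diameter $O(\rho/N)$ on a paraboloid. Up to an error $O(N^{-1})$ in $L^1$, the function $\hat\omega$ is supported where the time frequency is $O(\rho^2/N^2)$ and the space frequency is $O(\rho/N^2)$. Let $\Pi_{\Gamma'}$ be a smooth Fourier projection in $(t,w)$ to a large multiple of the slab that is tangent to this cap and has width $\rho/N$ and thickness $(\rho/N)^2$. It is bounded on every $L^p$, including $L^\infty$, and so
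\[
\|v_{\Gamma'}-\Pi_{\Gamma'}v_{\Gamma'}\|_\infty\lesssim N^{-1}\|f_{\Gamma'}\|_1.
\]
Now $\sum\|f_{\Gamma'}\|_1\le\|f_\Gamma\|_2$, because $|\supp f|\le1$. Hence $|Tf_\Gamma|\le2|\sum\Pi_{\Gamma'}v_{\Gamma'}|$ on the part of the box where $|Tf_\Gamma|>CN^{-1}\|f_\Gamma\|_2$. By (a) the caps have bounded overlap. The $\ell^2$ decoupling theorem for the paraboloid \cite{BD}, whose critical exponent is $q$, gives
\[
\Bigl\|\sum_{\Gamma'}\Pi_{\Gamma'}v_{\Gamma'}\Bigr\|_q\lesssim_\eps N^\eps\Bigl(\sum_{\Gamma'}\|v_{\Gamma'}\|_q^2\Bigr)^{1/2}.
\]
Summing over boxes with Minkowski's inequality produces the first term in \eqref{step}. The set where $|Tf_\Gamma|\le CN^{-1}\|f_\Gamma\|_2$ contributes the second term, by the $L^2$ bound for $T$.

Apply \eqref{step} repeatedly, starting from $\rho=\Lambda$, until $\rho\le\Lambda^{\beta/(2d)}$. This takes a bounded number of steps. On each final cube the support of $f$ has measure at most $\rho^d\Lambda^{-\beta}\le\Lambda^{-\beta/2}$. So \eqref{hy} yields
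\[
\|Tf\|_{L^q([1,4])}\lesssim_\eps\Lambda^\eps(\Lambda^{-\beta^2/2}+N^{-2\beta})\|f\|_2,
\]
and it remains to take $\eps$ small.
\end{proof}

\begin{prop}\label{single}
There is $c>0$ such that if $|\supp f|\le1$ and $|\theta\cap\supp f|\le\alpha\le1$ for all $\theta$, then $\|Tf\|_{L^q([1,4])}\lesssim\alpha^c\|f\|_2$.
\end{prop}

\begin{proof}
We use a Whitney decomposition, as in \cite{TVV}. Write $\Gamma\sim\Gamma'$ if the two cubes have the same side and are not adjacent, but their parents are. For dyadic $\Lambda_0\ge1$, the function $(Tf)^2$ is the sum of the products $Tf_\Gamma\,Tf_{\Gamma'}$ over adjacent or equal cubes of side $\Lambda_0$, and over pairs $\Gamma\sim\Gamma'$ of side $\Lambda\ge\Lambda_0$. By \eqref{hy}, the first group contributes $O((\Lambda_0^d\alpha)^{2\beta}\|f\|_2^2)$ in $L^{q/2}$.

Consider a pair $\Gamma\sim\Gamma'$ of side $\Lambda$. The product vanishes unless $\Lambda\lesssim\iota_0/r$. Call $\theta$ heavy if $|\theta\cap\supp f|>\Lambda^{-\beta}$; there are at most $\Lambda^\beta$ heavy cubes. Split $f_\Gamma$ and $f_{\Gamma'}$ into their heavy and light parts. Products containing a light part are estimated by Lemma~\ref{sparse} and \eqref{hy}. The product of the heavy parts is estimated by \eqref{bil} and Cauchy--Schwarz, with the factor $\Lambda^\beta\Lambda^{-2\beta}$. Altogether
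\[
\|Tf_\Gamma\,Tf_{\Gamma'}\|_{L^{q/2}([1,4])}\lesssim\Lambda^{-c}\|f_\Gamma\|_2\|f_{\Gamma'}\|_2 .
\]
Each cube has boundedly many partners, so the second group contributes $O(\Lambda_0^{-c}\|f\|_2^2)$. Choose $\Lambda_0\sim\alpha^{-1/(2d)}$.
\end{proof}

\subsection{Reduction to short times}
For the rest of this section, $I_n$ denotes a sequence of intervals with $|I_n|\to0$, and $h_n$ is a bounded sequence in $L^{q'}(I_n)$, extended by zero. We say that $h_n$ is \emph{null} if
\[
\sup_{J\subset I_n}\Bigl\|\int_JU(-t)h_n(t)\,dt\Bigr\|_2\to0,
\]
where the supremum is over intervals.

\begin{lma}\label{pair}
Let $h_n$ be null, and let $u_n$ be bounded in $L^\infty_tL^2_x$. Suppose that, uniformly over partitions of $I_n$ into intervals $J$ with left endpoints $t_J$,
\[
\sum_J\|u_n(t)-U(t-t_J)u_n(t_J)\|_{L^q(J)}^2\lesssim1 .
\]
Then $\iint h_n\overline{u_n}\to0$. The same holds with $U_0$ in place of $U$ throughout.
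\end{lma}

\begin{proof}
Divide $I_n$ into $k$ intervals with $\|h_n\|_{L^{q'}(J)}\lesssim k^{-1/q'}$. For fixed $k$, the linear solutions $U(t-t_J)u_n(t_J)$ contribute $o(1)$. The differences contribute $O(k^{1/2-1/q'})=O(k^{-\beta})$.
\end{proof}

Since $q'<2$, the hypothesis on $u_n$ holds whenever $(i\partial_t-H)u_n$ is bounded in $L^{q'}$.

Translate time so that $I_n$ begins at $0$. For distinct $s,t\in I_n$, let $\lambda(t,s)=\delta/|J|$, where $J$ is the smallest dyadic interval containing both points. Then $\lambda(t,s)|t-s|\le\delta$, and $\lambda(t,s)\to\infty$ uniformly. Take any $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $B_{R+1}$, and put
\begin{align*}
h_n^0&=(1-\chi)h_n,&\cA^0(t,s)&=U_0(t-s),\\
h_n^1&=\chi h_n,&\cA^1(t,s)&=m_{\lambda(t,s)}U(t-s).
\end{align*}
By \eqref{disp}, both families are bounded on $L^2$ and obey the dispersive estimate. Hence
\begin{equation}\label{decay}
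\|\cA^j(t,s)\|_{L^{q'}\to L^q}\lesssim|t-s|^{-2/q}.
\end{equation}

\begin{lma}\label{reduce}
If $\displaystyle\cB_n^j=\iint|\langle\cA^j(t,s)h_n^j(s),h_n^j(t)\rangle|\,ds\,dt\to0$ for $j=0,1$, then $h_n$ is null.
\end{lma}

\begin{proof}
The hypothesis persists when $h_n$ is restricted to a subinterval. So it suffices to show that $\iint h_n^j\overline{u_n}\to0$ for $u_n=U(t)f_n$ with $\|f_n\|_2\le1$.

For $j=0$, expanding the square of the $L^2$ norm shows that $h_n^0$ is null with respect to $U_0$. Choose $\chi_1\in C_c^\infty(B_{R+1})$ equal to $1$ near $\overline{B_R}$. The function $(1-\chi_1)u_n$ agrees with $u_n$ on the support of $h_n^0$. It solves the free equation with the forcing term $-[\Delta,\chi_1]u_n$, which is compactly supported in $x$ and bounded in $L^2_tH^{-1/2}_x$. The dual of Euclidean local smoothing, the Strichartz inequality and the Christ--Kiselev lemma \cite{CK} show that it satisfies the hypothesis of Lemma~\ref{pair} for $U_0$.

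Now let $j=1$. Let $J_n$ be the smallest dyadic interval containing $I_n$, and put $\lambda_n=\delta/|J_n|$. For this proof, redefine $P_{\lambda_n}=m_{\lambda_n}^{1/2}$, so that $\sum P_\lambda^2=1$ with $\lambda$ ranging over $\lambda_n,2\lambda_n,\dots$. For each $\lambda$, let $J$ range over the dyadic subintervals of $J_n$ of length $\delta/\lambda$. Take $\tilde\chi\in C_c^\infty$ as in \eqref{speed}. If $\lambda>\lambda_n$, then by \eqref{ls} we can choose $t_J\in J$ so that the functions $f_J=\tilde\chi P_\lambda u_n(t_J)$ satisfy
\[
\sum_J\|f_J\|_2^2\lesssim\|P_\lambda f_n\|_2^2.
\]
If $\lambda=\lambda_n$, take $t_J=0$ and $f_J=P_\lambda f_n$. By \eqref{speed},
\[
\iint h_n^1\overline{u_n}=\sum_\lambda\sum_J\Bigl\langle\int_JU(t_J-t)P_\lambda h_n^1(t)\,dt,\,f_J\Bigr\rangle+O(\lambda_n^{-1}).
\]
Apply Cauchy--Schwarz. For fixed $s\ne t$, the sum of $P_\lambda^2$ over those $\lambda$ for which $s$ and $t$ lie in the same $J$ is $m_{\lambda(t,s)}$. Therefore
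\[
\sum_\lambda\sum_J\Bigl\|\int_JU(-t)P_\lambda h_n^1\,dt\Bigr\|_2^2=\iint\langle\cA^1(t,s)h_n^1(s),h_n^1(t)\rangle\,ds\,dt\le\cB_n^1 .
\]
The interchange of sum and integral is justified by \eqref{decay}, which also holds for the partial sums.
\end{proof}

\subsection{An inverse Strichartz theorem}

\begin{prop}[Inverse Strichartz]\label{inverse}
Suppose that $h_n$ is not null. After passing to a subsequence, there are constants $c,C>0$ and a frame with $[t_n,t_n+r_n^2]\subset I_n$, which is near or else far on $[0,1]$, such that
\begin{equation}\label{conc}
\int_0^1\int_{|y|\le C}|r_n^2\tilde G_n^{-1}h_n|\,dy\,ds\ge c .
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{reduce} we may assume that $\cB_n^j\gtrsim1$ for one value of $j$. Write $h=h_n^j$ and $\cA=\cA^j$. All constants below are independent of $n$.

\emph{Step 1: the time scale.} Let $e(t)=\|h(t)\|_{q'}$, and for dyadic intervals $J$ let $e_J=|J|^{-1/q}\int_Je$. For any fixed $\varrho\in(q',2)$,
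\begin{equation}\label{carl}
\sum_Je_J^\varrho\lesssim\|e\|_{q'}^\varrho ;
\end{equation}
compare \cite{BV}. To see this, normalize $\|e\|_{q'}=1$ and split $e$ at the height $|J|^{-1/q'}$. By H\"older's inequality, the small parts contribute at most
\[
\sum_J|J|^{\varrho/q'-1}\int_Je^\varrho1_{\{|J|\le e^{-q'}\}}\lesssim\int e^{q'}=1.
\]
The large parts are even summable in $\ell^1$, since
\[
\sum_J|J|^{-1/q}\int_Je\,1_{\{|J|>e^{-q'}\}}\lesssim\int e^{q'}=1.
\]

Decompose $\cB_n^j$ into the integrals $\cB_{J,J'}$ over the Whitney squares $J\times J'$, $J\sim J'$. By \eqref{decay}, $\cB_{J,J'}\lesssim e_Je_{J'}$. Hence \eqref{carl} gives $\cB_n^j\lesssim\sup\cB_{J,J'}^{1-\varrho/2}$, and some square has $\cB_{J,J'}\gtrsim1$. By symmetry we may assume that $s\in J$, $t\in J'$ and $J$ precedes $J'$.

Write $|J|=r^2$, so that $r\to0$. Rescale so that $|J|=1$, preserving the $L^{q'}$ norm of $h$. Then $1\le t-s\le4$. Note that $\lambda=\lambda(t,s)$ is constant on $J\times J'$. The rescaled kernel of $m_\lambda$ is bounded by $k_\nu$, where $\nu=\lambda r$.

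\emph{Step 2: the amplitude.} Let
\[
\cB(h,h')=\int_{J'}\int_J|\langle\cA(t,s)h(s),h'(t)\rangle|\,ds\,dt.
\]
The Strichartz inequality for fixed $s$, and the dispersive estimate, give
\[
\cB(h,h')\lesssim\|h\|_{L^1_tL^2_x}\|h'\|_{L^{q'}},\qquad\cB(h,h')\lesssim\|h\|_{L^1}\|h'\|_{L^1}.
\]
The first bound also holds with $h$ and $h'$ interchanged.

We make three truncations, each of which changes $\cB(h,h)$ by an arbitrarily small amount. First discard the part of $h$ where $|h|<1/L$; it is small in $L^2$ when $L$ is large. What remains is bounded in $L^1$ and has support of measure $O(L^{q'})$. Next discard the part where $|h|>L'$, which is small in $L^1$ when $L'$ is large. Finally discard the times at which the spatial support has measure greater than $L''$; this part is small in $L^1_tL^2_x$ when $L''$ is large.

Fix $L$, $L'$ and $L''$, and call the result $\tilde h$. It is bounded in $L^1\cap L^\infty$, and $|\tilde h|\le|h|$. For some $s\in J$, the function $f=\tilde h(s)$ is bounded, has support of bounded measure, and satisfies
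\begin{equation}\label{corr}
\int_{J'}|\langle\cA(t,s)f,\tilde h(t)\rangle|\,dt\gtrsim1 .
\end{equation}

\emph{Step 3: the tube.} By Lemma~\ref{had} we may replace $\cA(t,s)f$ in \eqref{corr} by $m_\lambda Tf(t-s)$, with an error $O(r^2)$. If $j=0$, we use the flat operator $T$ and omit $m_\lambda$ and $k_\nu$ in what follows.

Split $f$ into boundedly many pieces with supports of measure at most one. By Proposition~\ref{single}, the cubes with $|\theta\cap\supp f|\le\alpha$ contribute $O(\alpha^c)$ to \eqref{corr}. Fix $\alpha$ small. Only boundedly many cubes remain, so \eqref{corr} holds with $f$ replaced by a single $f_\theta$.

By Lemma~\ref{tubes}, $|Tf_\theta|\le\eps+C1_E$, where $E$ is a union of $O(\eps^{-2})$ tubes. Fixing $\eps$ small, we obtain
\[
\iint(k_\nu*1_E)\,|\tilde h|\gtrsim1 .
\]
The time slices of $E$ have bounded measure, so $k_\nu*1_E\lesssim\nu^d$, and hence $\nu\gtrsim1$. Then $k_\nu*1_E$ is uniformly small outside a bounded neighborhood of $E$. It follows that $\iint|\tilde h|\gtrsim1$ over a bounded neighborhood of a single ray. In the original variables,
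\begin{equation}\label{tube}
\int_{J'\cap I_n}\int_{|x-x(t)|\le Cr}|h_n^j|\,dx\,dt\gtrsim r^{d/2}.
\end{equation}
Here $x(t)$ is a straight line if $j=0$. If $j=1$, it is a geodesic of speed $O(r^{-2})$ issuing from near $\supp\chi$.

\emph{Step 4: the frame.} By H\"older's inequality, any set of times of measure $\eps r^2$ contributes $O(\eps^{1/q}r^{d/2})$ to \eqref{tube}. In particular $|J'\cap I_n|\sim r^2$. If \eqref{tube} holds on a subinterval along which $x(t)$ is a geodesic, we take that subinterval as $[t_n,t_n+r_n^2]$ and obtain \eqref{conc}. For $j=1$ this produces a near frame.

Let $j=0$, and put $X_n=\sup_{J'}|x(t)|$. If $X_n\to\infty$, then the times at which $|x(t)|\le\eps X_n$ form an interval of length $O(\eps r^2)$. For small $\eps$, \eqref{tube} holds on one of the two complementary intervals, and we get a far frame. If $X_n$ is bounded, cut the line segment into boundedly many pieces of length less than $\frac12$. One of them satisfies \eqref{tube}. It comes within $Cr$ of $\{|x|\ge R+1\}$, so it lies in the flat region and is a geodesic. This gives a near frame.
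\end{proof}

\subsection{Weak limits in a frame}

\begin{prop}\label{weak}
Let $\Sigma$ be a compact interval, and consider a frame that is near, or far on $\Sigma$. Let $u_n$ be solutions of \eqref{eq} on $t_n+r_n^2\Sigma$ that are bounded in $L^\infty_tL^2_x\cap L^q_{t,x}$. Put $v_n=\tilde G_n^{-1}u_n$. Along a subsequence,
\[
v_n(s)\rightharpoonup v(s)\text{ in }L^2\text{ for every }s\in\Sigma,\qquad v_n\to v\text{ in }L^2_{\mathrm{loc}}(\Sigma\times\R^d),
\]
and $v$ solves \eqref{lim}. In particular, if $v$ vanishes at one time, then $v\equiv0$. The same is true for the linear equation.
\end{prop}

\begin{proof}
By \eqref{conj}, the functions $\langle v_n(s),\psi\rangle$ are equicontinuous for each $\psi\in C_c^\infty$. This gives the weak limits.

Let $\vartheta$ be the indicator of $\Sigma'\times B_C$, where $\Sigma'\subset\Sigma$ is an interval. In the near case, take $\Sigma'$ so short that the corresponding geodesic segment has length much less than $\iota$. Put
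\[
w_n=\vartheta(v_n-v),\qquad h_n=r_n^{-2}\tilde G_nw_n.
\]
We claim that $h_n$ is null. Granting this, Lemma~\ref{pair} gives $\iint w_n\overline{v_n}\to0$, and hence $w_n\to0$ in $L^2$. Then $F(v_n)\to F(v)$ in $L^1_{\mathrm{loc}}$, and we may pass to the limit in the equation.

To prove the claim we use Lemma~\ref{reduce}. We can choose $\chi$ so that, for large $n$, $h_n=h_n^1$ in the near case and $h_n=h_n^0$ in the far case. In the frame variables, $\cB_n^j$ is the integral over $\Sigma'\times\Sigma'$ of a bounded function. It suffices to show that this function tends to zero for fixed $s_1\ne s_2$.

Consider the near case. Lemma~\ref{had} allows us to replace $U$ by $K$. The operator
\[
K_n=G_n(s_1)^{-1}K(r_n^2(s_1-s_2))G_n(s_2)
\]
has a bounded kernel. The phase of this kernel has bounded Hessian, and its gradient vanishes at the origin because the two centers lie on one short geodesic. So the kernels are uniformly Lipschitz on compact sets. Since $w_n(s_2)$ is supported in $B_C$ and tends weakly to zero, $K_nw_n(s_2)$ is bounded in $L^2\cap L^\infty$ and tends to zero locally uniformly.

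After the multiplier is applied, the result is dominated by $k_{\nu_n}*|K_nw_n(s_2)|$ for some $\nu_n>0$. This tends to zero locally uniformly if $\nu_n\gtrsim1$, and it is always $O(\nu_n^{d/2})$. So its pairing with $w_n(s_1)$ tends to zero. The far case is the same, with $K_n=e^{i(s_1-s_2)\Delta}$ and no multiplier.
\end{proof}

\begin{cor}[Existence of a bubble]\label{bubble}
Let $u_n$ solve \eqref{eq}, or the linear equation, on intervals with $|I_n|\to0$. Suppose that the masses are bounded and $S_{I_n}(u_n)\sim1$. Along a subsequence there is a frame with $t_n\in I_n$ and $r_n^2\le|I_n|$, which is near or has $|x_n|\to\infty$, such that
\[
G_n(0)^{-1}u_n(t_n)\rightharpoonup\phi\ne0 .
\]
\end{cor}

\begin{proof}
Since $\iint F(u_n)\overline{u_n}=S_{I_n}(u_n)$, Lemma~\ref{pair} shows that $F(u_n)$ is not null. Proposition~\ref{inverse} provides a frame in which $\int_0^1\int_{B_C}|v_n|^{q-1}\ge c$. By Proposition~\ref{weak} and the $L^q$ bound, $v_n\to v$ in $L^{q-1}_{\mathrm{loc}}$. Thus $v\not\equiv0$, and so $v(0)\ne0$.
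\end{proof}

\section{The case of concentrated initial data}\label{s:conc}

In this section we show that a counterexample of nearly minimal mass cannot contain a narrow or outgoing bubble.

\begin{prop}\label{nobubble}
Assume that $M_c<M_*$. Let $u_n$ be solutions on $I_n=[t_n,t_n+\ell_n]$, with $\ell_n\to0$ and $\limsup M(u_n)\le M_c$. Suppose that $G_n(0)^{-1}u_n(t_n)\rightharpoonup\phi\ne0$ in a narrow or outgoing frame. Then $\liminf S_{I_n}(u_n)<\infty$.
\end{prop}

We first study the linear evolution of the bubble.

\subsection{Outgoing waves}

\begin{lma}\label{out}
Let $G$ be associated with $(x_0,\xi_0)$ and $r$, and put $\Lambda=|\xi_0|+r^{-1}$. Let $\psi$ be a Schwartz function such that
\begin{equation}\label{away}
|x_0+2t(\xi_0+\eta/r)|\ge R+1+c(1+t\Lambda)\quad\text{for all }t\ge0,\ \eta\in\supp\hat\psi .
\end{equation}
Then for every $A$,
\[
\|(U(t)-U_0(t))G(0)\psi\|_{L^\infty_tL^2_x\cap L^q([0,1])}\lesssim r^A,
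\]
with a constant depending only on $c$, $A$ and finitely many seminorms of $\psi$.
\end{lma}

\begin{proof}
Write $w=U_0(t)G(0)\psi$ as an integral over $\eta$. For $x\in B_{R+1}$, the $\eta$-gradient of the phase is $\gtrsim(1+t\Lambda)/r$, and its Hessian is $O(t\Lambda/r)$. Integration by parts gives
\[
|w|+\Lambda^{-1}|\nabla w|\lesssim r^A(1+t\Lambda)^{-A}\quad\text{on }B_{R+1}.
\]
With $\chi_1$ as in the proof of Lemma~\ref{reduce}, it follows that $\chi_1w$ is $O(r^A)$ and that $(i\partial_t-H)(1-\chi_1)w$ is $O(r^A)$ in $L^1_tL^2_x$. Now apply Lemma~\ref{str}.
\end{proof}

Condition \eqref{away} holds in particular when
\begin{equation}\label{cone}
|x_0|\ge R+3,\qquad x_0\cdot\xi_0\ge0,\qquad\langle\eta\rangle\ll r|\xi_0|\ \text{ on }\supp\hat\psi,
\end{equation}
because then $|x_0+2t\xi_0|^2\ge|x_0|^2+4t^2|\xi_0|^2$.

\subsection{Extinction}

\begin{lma}[Extinction]\label{ext}
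Let $(0,x_n,\xi_n,r_n)$ be a narrow frame. If $\phi\in L^2$, $s_n\to\infty$ and $\ell_n\to0$, then
\[
\|U(t)G_n(0)\phi\|_{L^q([s_nr_n^2,\ell_n])}\to0 .
\]
\end{lma}

\begin{proof}
We argue along subsequences and often drop the index $n$. Put $\Lambda=|\xi|+r^{-1}$, so that $\Lambda r^2\to0$. Either $r|\xi|\to\infty$ or $r\xi\to\xi_\infty$. By density we may assume that $\hat\phi\in C_c^\infty$, and in the second case that $-\xi_\infty\notin\supp\hat\phi$. Then $|\xi+\eta/r|\sim\Lambda$ for $\eta$ in some neighborhood $\mathcal N$ of $\supp\hat\phi$. Let $\phi_n=G_n(0)\phi$.

Suppose that the lemma fails. Corollary~\ref{bubble} provides a second frame $(t_n,x',\xi',r')$ with $t_n\ge s_nr^2$, which is near or has $|x'|\to\infty$. It also provides $\psi\in C_c^\infty$ such that $\psi_n=G_n'(0)\psi$ satisfies
\begin{equation}\label{refocus}
|\langle U(t_n)\phi_n,\psi_n\rangle|\ge c>0 .
\end{equation}

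\textbf{Case 1}: $r'/r\to\infty$. We compare the spectral distributions of $\phi_n$ and $\psi_n$. Put $\Lambda'=|\xi'|+1/r'$ and $E'=p(x',\xi')$. Direct computation gives
\[
\|H\phi_n\|_2\lesssim\Lambda^2,\qquad\|(H-E')\psi_n\|_2\lesssim\Lambda'/r'.
\]
In the second bound, the variation of the metric costs $r'|\xi'|^2\lesssim\Lambda'/r'$ in a near frame, and costs nothing if $|x'|\to\infty$. Let $\Pi_n$ be the spectral projection to $|H-E'|\le L\Lambda'/r'$. For $L$ large, $\psi_n$ is close to $\Pi_n\psi_n$. To contradict \eqref{refocus} it is therefore enough to show that $\Pi_n\phi_n\to0$.

If $\Lambda'/\Lambda\to\infty$, then $E'\sim(\Lambda')^2$ and $\Lambda'/r'=o(E')$, so this follows from the bound on $H\phi_n$.

Otherwise $\Lambda'/r'=o(\Lambda/r)$. Fix a large $L'$ and put $\tau=L'r/\Lambda$. For large $n$, the Fej\'er kernel gives
\[
\|\Pi_n\phi_n\|_2^2\lesssim\frac1\tau\int_{-\tau}^\tau|\langle U(t)\phi_n,\phi_n\rangle|\,dt .
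\]
Since $\tau\le L'r^2$, we may use \eqref{window}, and we find that the integrand is $O(\langle\Lambda t/r\rangle^{-1})+o(1)$. Indeed, if $r|\xi|$ is bounded, then $s\sim\Lambda t/r$, and this is the dispersive estimate for $e^{-is\cH_\infty}$. If $r|\xi|\to\infty$, then $s\to0$, and the centers of the two packets are a distance $\sim\Lambda|t|$ apart. So $\limsup\|\Pi_n\phi_n\|_2^2\lesssim(\log L')/L'$, and $L'$ is arbitrary.

\textbf{Case 2}: $r'\lesssim r$. Here $\psi_n$ is supported within distance $O(r)$ of $x'$. Put
\[
\sigma^2=\min(t_n,\Lambda^{-1}),\qquad\text{so that}\qquad\sigma\to0,\quad r/\sigma\to0,\quad r^{-1}\le\sigma^{-2}.
\]
Expand $\phi_n$ in the coherent states $\gamma_z$ of width $\sigma$, where $z=(y,\eta)$:
\[
\langle U(t_n)\phi_n,\psi_n\rangle=(2\pi)^{-d}\int c(z)\langle U(t_n)\gamma_z,\psi_n\rangle\,dz,\qquad c(z)=\langle\phi_n,\gamma_z\rangle .
\]
Both factors in the integrand are bounded in $L^2(dz)$, and $|c|\lesssim\sigma^{-d/2}\|\phi_n\|_1\lesssim(r/\sigma)^{d/2}$. Fix a large $L$ and let
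\[
\Omega=\{|y-x_n|\le L\sigma,\ \eta\in\xi+r^{-1}\mathcal N\}.
\]
The marginals of $|c|^2$ are, up to constants, $|\phi_n|^2$ and $|\hat\phi_n|^2$ convolved with Gaussians of widths $\sigma$ and $\sigma^{-1}$. Hence $\Omega^c$ contributes $O(L^{-1})+o(1)$. Also $|\Omega|\lesssim(L/\sigma)^d$, so errors of size $\sigma^A$ on $\Omega$ are negligible when $A$ is large.

Split $t_n=t'+t''$ as follows. If $\Lambda t_n$ is bounded, take $t'=t_n\sim\sigma^2$ and $t''=0$. If $\Lambda t_n\to\infty$, then $\sigma^2=\Lambda^{-1}$, and we take $t'=s_*\sigma^2$. By nontrapping we can choose $s_*$, independently of $L$, so that at time $t'$ all trajectories from $\Omega$ are outside $B_{R+3}$ and moving outward. In either case, for $z\in\Omega$,
\[
U(t_n)\gamma_z=w_z+O_{L^2}(\sigma^A),\qquad w_z=U_0(t'')G_z(t'/\sigma^2)\Psi_z .
\]
This follows from Lemma~\ref{coh} and, when $t''>0$, from Lemma~\ref{out}. To apply the latter, truncate $\hat\Psi_z$ to the ball of radius $\sigma^{-1/2}$, at a cost $O(\sigma^\infty)$, so that \eqref{cone} holds.

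Let $x_z$ be the position at time $t_n$ of the trajectory from $z$, and put $\rho=\sigma+t''/\sigma$. Since $xU_0(t)=U_0(t)(x+2tD)$, each component of $\rho^{-1}(x-x_z)w_z$ has the same form as $w_z$, with $\Psi_z$ replaced by another bounded family of Schwartz functions. Every family of this form satisfies the Bessel inequality
\[
\int_\Omega|\langle w_z,f\rangle|^2\,dz\lesssim\|f\|_2^2.
\]
This is Schur's test: the Gram kernel decays rapidly in the rescaled distance between the phase space centers at time $t'$, and the Hamilton flow preserves $dz$. Writing $x_z-x'=(x-x')-(x-x_z)$, we conclude that
\[
\int_\Omega|x_z-x'|^2|\langle w_z,\psi_n\rangle|^2\,dz\lesssim r^2+\rho^2\lesssim\rho^2 .
\]
So the part of $\Omega$ outside $\Omega_1=\{z\in\Omega:|x_z-x'|\le L\rho\}$ contributes $O(L^{-1})+o(1)$.

It remains to see that $\Omega_1$ is small. Fix $y$ and the direction of $\eta$. As $|\eta|$ varies, $x_z$ moves along one geodesic at a rate comparable to $t_n$. By \eqref{length}, the values of $|\eta|$ for which $z\in\Omega_1$ form a set of measure
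\[
O(L\rho/t_n)=O(L/\sigma).
\]
On $\Omega$ we have $|\eta|\sim\Lambda$, and the directions of $\eta$ fill a solid angle $O((r\Lambda)^{1-d})$. In polar coordinates we therefore get $|\Omega_1|\lesssim(L\sigma)^dr^{1-d}L/\sigma$, whence
\[
\int_{\Omega_1}|c|^2\,dz\lesssim L^{d+1}r/\sigma\to0 .
\]
Altogether $\limsup|\langle U(t_n)\phi_n,\psi_n\rangle|\lesssim L^{-1}$. For large $L$ this contradicts \eqref{refocus}.
\end{proof}

\begin{cor}[Convergence of linear propagators]\label{linconv}
Consider a frame that is outgoing, or narrow with $x_n$ convergent. Let $\ell_n\to0$, $s_0\ge0$ and $\psi\in L^2$. Then, with $t=t_n+r_n^2s$,
\[
\|U(r_n^2(s-s_0))G_n(s_0)\psi-G_n(s)e^{-i(s-s_0)\cH_\infty}\psi\|_{L^q([t_n+r_n^2s_0,\,t_n+\ell_n])}\to0 .
\]
\end{cor}

\begin{proof}
Moving the frame forward along its trajectory preserves its type, so we may take $s_0=0$. By the Strichartz inequality it suffices to treat a dense set of $\psi$, along a subsequence of any given subsequence. In the narrow case, combine \eqref{window} with Lemma~\ref{ext}.

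In the outgoing case, Galilean invariance gives $G_n(s)e^{is\Delta}\psi=U_0(r_n^2s)G_n(0)\psi$, so we need only check \eqref{away}. If $r_n|\xi_n|\to\infty$, then \eqref{cone} holds for any $\hat\psi\in C_c^\infty$. Otherwise we may assume that $r_n\xi_n\to\xi_\infty$, $|x_n|\to\infty$ and $x_n/|x_n|\to e$. Take $\hat\psi\in C_c^\infty$ vanishing near the half-line $-\xi_\infty-[0,\infty)e$. Such $\psi$ are dense because $d\ge2$. For them $|x_n+2t(\xi_n+\eta/r_n)|\gtrsim|x_n|+t/r_n$, which gives \eqref{away}.
\end{proof}

\subsection{Proof of Proposition~\ref{nobubble}}
We have $\|\phi\|_2^2\le M_c<M_*$, and the limit equation is Euclidean. By Theorem~\ref{dodson} it has a solution $v\in L^q([0,\infty))$ with $v(0)=\phi$. Let $\tilde v_n$ solve the linear problem
\[
(i\partial_t-H)\tilde v_n=r_n^{-2}\tilde G_n[\kappa_\infty F(v)],\qquad\tilde v_n(t_n)=G_n(0)\phi .
\]
We claim that
\begin{equation}\label{embed}
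\|\tilde v_n-\tilde G_nv\|_{L^q(I_n)}\to0 .
\end{equation}
By the Duhamel formula, both functions depend linearly on the pair $(\phi,\kappa_\infty F(v))\in L^2\times L^{q'}$, with uniform bounds. By density we may therefore replace the forcing term with one in $L^1_sL^2_y\cap L^{q'}$. Then \eqref{embed} follows from Corollary~\ref{linconv}, Minkowski's inequality and dominated convergence.

Let $w_n$ be the solution of \eqref{eq} with $w_n(t_n)=u_n(t_n)-G_n(0)\phi$. Weak convergence gives
\[
M(w_n)=M(u_n)-\|\phi\|_2^2+o(1).
\]
So $M(w_n)$ eventually stays below a number smaller than $M_c$. By the definition of $M_c$, the solution $w_n$ exists on $[t_n,t_n+1]$ and is bounded in $L^q$ there. The functions $\hat w_n=\tilde G_n^{-1}w_n$ tend weakly to zero at $s=0$. By Proposition~\ref{weak}, $\hat w_n\to0$ in $L^2_{\mathrm{loc}}([0,\infty)\times\R^d)$.

The function $\tilde v_n+w_n$ is bounded in $L^q(I_n)$ and equals $u_n$ at time $t_n$. Put $\kappa_n=\kappa(x_n(t)+r_ny)$. By \eqref{embed}, the error with which $\tilde v_n+w_n$ solves \eqref{eq} is, in the frame variables,
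\[
\kappa_\infty F(v)-\kappa_n\bigl[F(v+\hat w_n)-F(\hat w_n)\bigr]+o_{L^{q'}}(1).
\]
The main term tends to zero locally in measure and is $O(|v|(|v|+|\hat w_n|)^{4/d})$. By H\"older's inequality, the $q'$-th powers of these majorants are uniformly integrable and tight. So the error tends to zero in $L^{q'}$. Proposition~\ref{stab} now shows that $S_{I_n}(u_n)$ is bounded along our subsequence.\qed

\begin{rmk}
Let $\mu=-1$, and take a frame with $\xi_n=0$ and $|x_n|\to\infty$. Repeat the argument with $w_n=0$ and $v=e^{is}Q$ on $0\le s\le s_*$. It shows that the solutions with data $G_n(0)Q$, which have mass $M_*$, satisfy
\[
S_{[t_n,t_n+s_*r_n^2]}(u_n)\to s_*\|Q\|_q^q.
\]
Since $s_*$ is arbitrary, \eqref{bound} fails at $M=M_*$.
\end{rmk}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

Suppose that $M_c<M_*$. Then there are solutions $u_n$ with $M(u_n)\le M_c+\frac1n$ and $S_I(u_n)\ge3n^2$ on some compact interval $I$ of length at most one. By subdividing, we find intervals $I_n$ with
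\[
|I_n|\le\tfrac1n,\qquad S_{I_n}(u_n)=3n .
\]
Divide $I_n$ into $3n$ consecutive intervals, on each of which $S(u_n)=1$. Let $J_n$ be a shortest one among the middle $n$. The equation is invariant under $u(t)\mapsto\overline{u(-t)}$. We may therefore assume that at least $(n-1)/2$ of the middle intervals lie to the right of $J_n$.

Apply Corollary~\ref{bubble} on $J_n$. We obtain a frame with $t_n\in J_n$ and $r_n^2\le|J_n|$ in which $G_n(0)^{-1}u_n(t_n)\rightharpoonup\phi\ne0$. The size $S(u_n)$ tends to infinity on both sides of $t_n$. Along a subsequence, one of three cases occurs.

\textbf{Case 1}: \emph{the frame is narrow}. This contradicts Proposition~\ref{nobubble}.

\textbf{Case 2}: $|x_n|\to\infty$. Time reversal changes the sign of $\xi_n$, and in this case either direction of time is available. So we may assume that $x_n\cdot\xi_n\ge0$. The frame is then outgoing, which again contradicts Proposition~\ref{nobubble}.

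\textbf{Case 3}: \emph{the frame is near and $r_n^2|\xi_n|$ is bounded below}. In the variable $s$, the center travels along a geodesic with speed comparable to one. By nontrapping there is $s_*$ such that, at the time $t_n^*=t_n+s_*r_n^2$, the center is outside $B_{R+3}$ and moving outward for all large $n$.

Each middle interval has length at least $r_n^2$, and unboundedly many of them follow $J_n$. Hence for large $n$ the interval $[t_n,t_n^*]$ lies within the middle intervals and meets at most $s_*+2$ of them. Thus
\[
S_{[t_n,t_n^*]}(u_n)\le s_*+2 .
\]
We may therefore apply Proposition~\ref{weak} with $\Sigma=[0,s_*]$. Since $v(0)=\phi\ne0$, we get
\[
G_n(s_*)^{-1}u_n(t_n^*)\rightharpoonup v(s_*)\ne0 .
\]
The frame $(t_n^*,x_n(t_n^*),\xi_n(t_n^*),r_n)$ is near and has $r_n|\xi_n(t_n^*)|\to\infty$, so it is outgoing. Its operator at $s=0$ differs from $G_n(s_*)$ only by a unimodular constant. The last $n$ intervals still lie to the right of $t_n^*$, so Proposition~\ref{nobubble} is contradicted once more.

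Hence $M_c\ge M_*$, that is, $\mathcal Z(M)<\infty$ for every $M<M_*$. By Proposition~\ref{lwp}, all solutions of mass at most $M$ are global. Summing over unit time intervals gives \eqref{bound}.\qed

\end{document}
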